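\documentclass[11pt]{amsart}
\usepackage[a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}

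\begin{document}

\title[Generic SYZ fibers and holomorphic disks]{Generic SYZ fibers and holomorphic disks\\ with application to Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary maximal degeneration of Calabi-Yau manifolds, we prove that holomorphic disks of bounded degree end only on SYZ tori lying near finitely many rational walls. Nothing is assumed about singular fibers. As an application, every such Calabi-Yau manifold contains an open family of Lagrangian tori with the following property: for each torus and each $E$, there is a compatible integrable complex structure for which the torus bounds no non-constant disk of area at most $E$. These tori are therefore unobstructed for all local systems, and their Floer cohomology is classical. The theorem on walls also holds for affine log Calabi-Yau varieties with maximal boundary.
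\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The proposal of Strominger-Yau-Zaslow \cite{SYZ} describes the mirror of a Calabi-Yau manifold as a moduli space of Lagrangian tori with flat connections. In Floer theory this makes sense only if the tori are \emph{unobstructed}, that is, if the holomorphic disks they bound contribute zero to the curvature $m_0$.

Hong-Kim-Lau \cite{HKL} construct mirrors of Grassmannians by gluing the deformation spaces of tori and of immersed SYZ fibers. Their first step is an unobstructedness lemma for Lagrangians all of whose disks have positive Maslov index, a hypothesis which they check in explicit local models. No such argument is available on a compact Calabi-Yau $n$-fold. There every disk on an SYZ fiber has Maslov index zero. The disks come in families of expected dimension $n-3$, so for $n\geq 3$ a generic almost complex structure need not remove them. For this reason the family Floer theory of Fukaya \cite{Fuk02}, Tu \cite{Tu} and Abouzaid \cite{Ab} takes unobstructedness, or the absence of disks, as a hypothesis. The mirror constructed by Yuan \cite{Yuan} is a priori only the zero locus of an obstruction ideal.

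Kontsevich-Soibelman \cite{KS01,KS06} and Fukaya \cite{Fuk05} predicted a much simpler picture near a large complex structure limit. Disks should converge to trees in the base, the fibers which bound them should lie over walls of codimension one, and a generic fiber should bound no disk at all.

This paper has two goals. The first is to prove that disks are confined to walls in every maximal degeneration. The second is to turn this statement about a degenerating complex manifold into one about a fixed Lagrangian torus in a fixed symplectic manifold. We now state the results.

\subsection{Walls in a maximal degeneration}

Let $(S,0)$ be a smooth pointed complex curve with local coordinate $t$. A \emph{maximal degeneration} is a smooth projective family over $S\setminus\{0\}$ whose fibers $X_t$ are connected $n$-folds with trivial canonical bundle, and whose monodromy on $H^n(X_t)$ has a Jordan block of size $n+1$.

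After a base change the family has a minimal model $\cX\to S$. Its special fiber contains a point $x$ near which $t=z_1\cdots z_{n+1}$ in local coordinates (Section \ref{sec:max}). The SYZ tori near $x$ are
$$
\bT_{r,t}=\{z\in X_t: |z_i|=|t|^{r_i}\text{ for all }i\},\qquad
r\in\sigma:=\Big\{r\in\R_{>0}^{n+1}:\sum r_i=1\Big\}.
$$
The simplex $\sigma$ is an open top cell of the essential skeleton. The \emph{degree} of a disk or a sphere is its intersection number with a fixed hyperplane section of $\cX$ not passing through $x$.

\begin{thmx}[Section \ref{sec:walls}]\label{thm:A}
For each $d$ there is a finite union $\cW_d$ of rational hyperplanes with the following property. Let $K\subset\sigma\setminus\cW_d$ be compact, and let $t\neq0$ be sufficiently small, depending on $K$ and $d$. Then for every $r\in K$, the torus $\bT_{r,t}$ bounds no non-constant holomorphic disk in $X_t$ of degree at most $d$. It also meets no non-constant holomorphic sphere of degree at most $d$.
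\end{thmx}

We do not assume that the degeneration is toric, that the special fiber has normal crossings, or that the tori extend to a fibration of $X_t$. The only global input is that the one-dimensional strata of the special fiber are rational curves with two ends.

\begin{remark}
The algebraic counterparts of these walls appear in the non-archimedean theory of Keel-Yu \cite{KY} and in the logarithmic theory of Gross-Siebert \cite{GS}. The induction on trees in Lemma \ref{lem:walls} is modeled on their arguments. Tropical limits of holomorphic curves have been studied by Nishinou-Siebert \cite{NS}, Nishinou \cite{Nis} and Parker \cite{Par}, among others. Here the boundary tori collapse to a point and the total space is singular, so we construct the limit directly, using Blaschke products.
\end{remark}

\subsection{Unobstructedness of SYZ fibers}

Let $\cY\to S$ be a projective semistable model of a maximal degeneration. Let $\omega$ be a K\"ahler form on a neighborhood of its special fiber. The nearby fibers are all symplectomorphic, and we denote any of them by $(X,\omega)$. Every polarization of the family arises in this way from a suitable $\cY$, and so does every positive real combination of polarizations.

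\begin{thmx}[Section \ref{sec:symp}]\label{thm:B}
There are an open ball $P\subset\R^n$ and a symplectic embedding $T^n\times P\to X$ whose fibers $L_\mu$, $\mu\in P$, satisfy the following.
\begin{enumerate}
\item $L_\mu$ has zero Maslov class, and $[L_\mu]\neq0$ in $H_n(X;\R)$.
\item For every $\mu\in P$ and every $E>0$, there is an $\omega$-compatible integrable complex structure on $X$ for which $L_\mu$ bounds no non-constant stable holomorphic disk of area at most $E$.
\end{enumerate}
\end{thmx}

The tori $L_\mu$ are the vanishing tori at $x$. Theorem \ref{thm:B} says that the moduli spaces of disks are \emph{empty} up to any given energy. It therefore involves no virtual technique and no choice of coefficients. In the Floer theory of Fukaya-Oh-Ohta-Ono \cite{FOOO} it has the following consequence.

\begin{thmx}[Section \ref{sec:floer}]\label{thm:C}
\leavevmode
\begin{enumerate}
\item For every $\mu\in P$, every local system $\nabla$ on $L_\mu$ with holonomy in $\Lambda_{\rm U}$, and every $b\in H^1(L_\mu;\Lambda_+)$, the brane $(L_\mu,\nabla,b)$ is unobstructed. Its self-Floer cohomology is isomorphic to $H^*(T^n;\Lambda)$.
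\item Every Lagrangian torus which is Lagrangian isotopic to $L_\mu$ is unobstructed for all $\nabla$ and $b$.
\end{enumerate}
\end{thmx}

Thus if the vanishing torus extends to a Lagrangian fibration of $X$ with connected smooth locus, then all smooth fibers are unobstructed, whatever the singular fibers are.

\begin{remark}
The closest earlier result is due to Venugopalan-Woodward \cite{VW}. For rational symplectic manifolds, they show that a moment fiber in a toric piece of a multiple cut admits a weak bounding cochain. This overlaps with the unobstructedness in Theorem \ref{thm:C}. Solomon \cite{Sol} proved unobstructedness in the presence of a suitable anti-symplectic involution. Both arguments make the contributions of disks cancel. They do not remove the disks, and do not give Theorems \ref{thm:A} and \ref{thm:B}.

Shelukhin-Tonkonog-Vianna \cite{STV} suggested approaching the unobstructedness of Calabi-Yau fibers through their concavity theorem. We use that theorem to pass from (1) to (2) in Theorem \ref{thm:C}.
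\end{remark}

\begin{example}
The pencil $Z_0\cdots Z_4=t(Z_0^5+\dots+Z_4^5)$ is a maximal degeneration of quintic threefolds. Disks on its SYZ fibers have expected dimension zero, so no transversality argument excludes them. By Theorem \ref{thm:B}, for any energy bound there is a compatible complex structure, that of a quintic in this pencil, for which there are none.
\end{example}

\subsection{Affine log Calabi-Yau varieties}

Let $U$ be a smooth affine variety of dimension $n\geq2$. Suppose that $U=\cX\setminus D$, where $(\cX,D)$ is a projective divisorially log terminal (dlt) pair, $D$ is reduced, and $K_\cX+D\sim0$. Suppose also that $n$ components of $D$ meet at a point $x$, with local equations $z_1,\dots,z_n$. Degrees are defined as above.

\begin{thmx}[Section \ref{sec:walls}]\label{thm:D}
For each $d$ there is a finite union $\cW_d\subset\R^n$ of rational hyperplanes with the following property. Let $K\subset\R^n_{>0}\setminus\cW_d$ be compact and let $\lambda$ be sufficiently large. Then for every $r\in K$, the torus $\{|z_i|=e^{-\lambda r_i}\}$ bounds no non-constant holomorphic disk in $U$ of degree at most $d$.
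\end{thmx}

The anti-canonical complement in $\mathrm{Gr}(2,\C^n)$ used in \cite{HKL} is of this type. Its volume form restricts to the invariant form on an open algebraic torus, so a dlt modification of the pair has such a point $x$. The disks inside the complement are exactly those of Maslov index zero, which cause the wall-crossing studied in \cite{HKL} and, for $\mathrm{Gr}(2,\C^4)$, by Yu-Yuan \cite{YY}.

\begin{remark}
The complex structure in Theorem \ref{thm:B} depends on $E$. We do not compute the wall-crossing transformations, and we do not fill in the points of the mirror coming from singular fibers. For a general compact Calabi-Yau manifold both tasks lie beyond the methods of this paper.
\end{remark}

\subsection*{Notations}

We write $\Lambda$ for the Novikov field over $\C$ with parameter $T$, $\Lambda_0$ for its valuation ring, $\Lambda_+$ for the maximal ideal, and $\Lambda_{\rm U}=\Lambda_0\setminus\Lambda_+$. The closed unit disk is $\bD$. For finite sets $J\subset I$, we regard $\R^J$ as a coordinate subspace of $\R^I$.

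\section{Review of log Calabi-Yau pairs}

\subsection{Strata}

In this paper a \emph{log Calabi-Yau pair} $(\cX,D)$ consists of a normal variety $\cX$ of dimension $m\geq2$, projective over a base $S$, and a reduced divisor $D=\sum_{i\in I}D_i$. We require that the pair is dlt and that $K_\cX+D\sim0$. The base is either a point or a smooth affine curve. In the second case $D$ is the fiber over $0\in S$, and all maps and estimates are considered over a fixed closed disk around $0$. In both cases, then, we work on a compact space.

A \emph{stratum} is a connected component of $D_J=\bigcap_{i\in J}D_i$ for some non-empty $J\subset I$.

\begin{lemma}\label{lem:strata}
\leavevmode
\begin{enumerate}
\item Each stratum in $D_J$ is normal and irreducible of dimension $m-|J|$. The pair has simple normal crossings at its generic point.
\item A one-dimensional stratum which contains a zero-dimensional stratum is isomorphic to $\bP^1$, and contains exactly two of them.
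\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Theorem 4.16]{Kol}.

Part (2) is also well known, see \cite{NX,NXY}. Let $C$ be the stratum, which is a smooth complete curve. The iterated residue of a generator of $\cO(K_\cX+D)$ is a non-zero rational $1$-form $\theta$ on $C$. By adjunction \cite[4.18, 4.19]{Kol}, the divisor $-\mathrm{div}\,\theta$ is effective and has coefficients at most one. Its points of coefficient one are the zero-dimensional strata on $C$. As the divisor is integral, $\theta$ has no zeros and its poles are simple. If there is a pole then $\deg K_C<0$. Hence $C\cong\bP^1$, and there are exactly two poles.
\end{proof}

\subsection{Maximal degenerations}\label{sec:max}

By semistable reduction, a maximal degeneration has, after a base change, a smooth projective model $\cY\to S$ whose special fiber is reduced with simple normal crossings.

\begin{lemma}\label{lem:model}
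After shrinking $S$, there is a birational map $\cY\dashrightarrow\cX$ over $S$ with the following properties.
\begin{enumerate}
\item It is an isomorphism over $S\setminus\{0\}$.
\item $(\cX,X_0)$ is a log Calabi-Yau pair with $m=n+1$, and it has a zero-dimensional stratum.
\item The inverse map is an isomorphism near each zero-dimensional stratum of $\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fujino \cite{Fuj}, the minimal model program for $\cY$ over $S$ ends with a dlt pair $(\cX,X_0)$, where $X_0$ is reduced and $K_\cX+X_0$ is trivial near $X_0$. The program only contracts $K$-negative curves, and these lie in the special fiber. This gives (1).

The dual complex of $X_0$ is the essential skeleton of the degeneration. It has dimension $n$ when the monodromy has a Jordan block of size $n+1$ \cite{NX}. This gives (2).

If the inverse map is not an isomorphism at a point, then every divisor centered at that point has strictly larger discrepancy on $\cX$ than on $\cY$ \cite[Lemma 3.38]{KM}. Its discrepancy is then greater than $-1$, so the point is not a stratum. This gives (3).
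\end{proof}

\subsection{Distance functions}\label{sec:dist}

Let $(\cX,D)$ be a log Calabi-Yau pair with a zero-dimensional stratum $x$. Label the components through $x$ by $1,\dots,m$, and let $z_1,\dots,z_m$ be local coordinates which define them.

Embed $\cX$ in $\bP^N\times S$, with homogeneous coordinates $Z_0,\dots,Z_N$ which do not vanish at $x$. Choose $a\geq1$ such that the sheaves $\cO(a)\otimes\cO(\pm D_i)$ are globally generated for all $i\in I$. Choose finitely many sections $F_{i,\alpha}$ which generate $\cO(a)\otimes\cO(-D_i)$, and one section $G_i$ of $\cO(a)\otimes\cO(D_i)$. Taking them generic, we may assume that each generates the stalk of its sheaf at $x$.

We shrink and rescale the coordinates so that all of these sections, and the $Z_b$, generate their sheaves on the closure of the ball $\bB=\{\sum|z_i|^2<1\}$. For a degeneration we also arrange that $t=z_1\cdots z_m$, rescaling $t$ if necessary. Any smaller ball would serve equally well.

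Define $\ell=(\ell_i)_{i\in I}\colon\cX\setminus D\to\R^I$ by
\begin{equation}\label{eq:ell}
\ell_i=a\log\max_b|Z_b|-\log\max_\alpha|F_{i,\alpha}|.
\end{equation}
The function $\ell_i$ is bounded below, and it tends to $+\infty$ exactly along $D_i$. Near a point where $D_i$ has a local equation $z$, we have $\ell_i=-\log|z|+O(1)$.

For a holomorphic map $u\colon\bD\to\cX\setminus D$ with $u(\partial\bD)\subset\bB$, its degree $\deg u$ is the number of zeros of $Z_0\circ u$.

\section{Tropical limits of holomorphic disks}\label{sec:trop}

We keep the setting of Section \ref{sec:dist}. A vector $r\in\R^m$ is extended by zero to $\R^I$.

\begin{definition}\label{def:adm}
Let $r\in\R^m_{>0}$. An \emph{admissible sequence} of degree at most $d$ at $r$ consists of numbers $\lambda_k\to\infty$ and holomorphic maps $u_k\colon\bD\to\cX\setminus D$ such that
\begin{enumerate}
\item $u_k(\partial\bD)\subset\bB$, and $-\lambda_k^{-1}\log|z_i\circ u_k|\to r_i$ uniformly on $\partial\bD$ for $i\leq m$,
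\item $\deg u_k\leq d$,
\item $\lambda_k^{-1}\,\ell\circ u_k$ is bounded on $\bD$, uniformly in $k$,
\item $u_k(\bD)$ is not contained in $\bB$.
\end{enumerate}
\end{definition}

Put $M=2ad$ and $\cM_d=\{v\in\Z^I:|v_i|\leq aM\text{ for all }i\}$. We orient a rooted tree away from its root, which we draw at the top. The \emph{slope} of an affine map on an edge is its derivative in the downward direction.

\begin{proposition}\label{prop:tree}
For each $d$ there is an integer $N(d)$ with the following property. Given an admissible sequence of degree at most $d$ at $r$, there are a rooted metric tree $\Gamma$ and a continuous map $h\colon\Gamma\to\R^I_{\geq0}$, affine on each edge, such that the following hold.
\begin{enumerate}
\item $\Gamma$ has at most $N(d)$ edges, and every vertex has an edge below it. The slopes of $h$ lie in $\cM_d$, and vanish on the unbounded edges.
\item The root is mapped to $r$. It lies on a single edge, whose slope is non-zero.
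\item Let $\xi$ be another vertex, and put $J=\{i:h_i(\xi)>0\}$. Let $v$ be the slope of the edge above $\xi$, and let $v_1,\dots,v_l$ be the slopes of the edges below it. Then $|J|\leq m$, and
\begin{enumerate}
\item if $|J|=m$, then $v=v_1+\dots+v_l$;
\item if $|J|=m-1$ and $v\notin\R^J$, then $v_j\notin\R^J$ for some $j$.
\end{enumerate}
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. We pass to subsequences freely, and often drop the index $k$ from $u$, $\lambda$, and the objects built from them.

\subsection{Replacing a disk by polynomials}

By Definition \ref{def:adm} (4), the disk meets the shell $\frac12<|z|<1$. Choose a point of $\bD$ which maps to this shell and at which none of the sections $Z_b,F_{i,\alpha}$ vanishes. Move this point to $0$ by an automorphism of $\bD$. Then
\begin{equation}\label{eq:center}
\ell_i(u(0))=O(1)\quad\text{for some fixed }i\leq m.
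\end{equation}

\begin{lemma}\label{lem:poly}
There are polynomials $P_b$ and $P_{i,\alpha}$ of degree at most $M$, with all roots in $\bD\setminus\{0\}$, such that
\begin{equation}\label{eq:poly}
\ell_i\circ u=a\log\max_b|P_b|-\log\max_\alpha|P_{i,\alpha}|+o(\lambda)
\end{equation}
uniformly on $|\zeta|\leq\frac12$. Their leading coefficients are $1$ and $e^{-\lambda r_i}$ respectively.
\end{lemma}

\begin{proof}
Write $\beta_q(\zeta)=(\zeta-q)/(1-\bar q\zeta)$. Trivialize $u^*\cO(1)$ so that $Z_0\circ u$ is the product of the $\beta_q$ over its zeros $q$. Since $u$ avoids $D$, the sections $Z_b$, $F_{i,\alpha}$ and $G_i$ all pull back to holomorphic functions on $\bD$.

Let $\nu_i$ be the winding number of $z_i\circ u$ along $\partial\bD$ for $i\leq m$, and let $\nu_i=0$ for the other $i$. By the argument principle, the three kinds of functions have
$$
\deg u,\qquad a\deg u+\nu_i,\qquad a\deg u-\nu_i
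$$
zeros respectively. The last number is non-negative, so the first two are at most $M$.

Let $f=F_{i,\alpha}\circ u$. On $\partial\bD$ we have $\log|f|=-\lambda r_i+o(\lambda)$. Dividing $f$ by the product of the $\beta_q$ over its zeros gives a nowhere vanishing function with the same modulus on the boundary. The maximum principle then gives
$$
\log|f|=-\lambda r_i+\sum_q\log|\beta_q|+o(\lambda)\quad\text{on }\bD.
$$
On $|\zeta|\leq\frac12$, the ratio $|\beta_q(\zeta)|/|\zeta-q|$ lies between $\frac23$ and $2$. So we may take $P_{i,\alpha}=e^{-\lambda r_i}\prod_q(\zeta-q)$. The functions $Z_b\circ u$ are treated in the same way. Now \eqref{eq:poly} follows from \eqref{eq:ell}.
\end{proof}

For a polynomial $Q=c\prod_q(\zeta-q)$, a point $p\in\C$ and $s\geq0$, put
$$
\|Q\|_{p,s}=|c|\prod_q\max\big(e^{-s\lambda},|p-q|\big).
$$
Define $H(p,s)\in\R^I$ by
$$
H_i(p,s)=\lambda^{-1}\Big(a\log\max_b\|P_b\|_{p,s}-\log\max_\alpha\|P_{i,\alpha}\|_{p,s}\Big).
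$$
Each function $s\mapsto\lambda^{-1}\log\|Q\|_{p,s}$ occurring here is convex and piecewise linear, with integer slopes in $[-M,0]$. The same holds for a maximum of such functions. Hence $s\mapsto H(p,s)$ has slopes in $\cM_d$, and at most $(|I|+1)M$ break points.

\subsection{Choosing the scale}

We have $H(0,0)=r$. For each $k$ the function $H(0,s)$ is constant for large $s$, with value $\lambda^{-1}\ell(u(0))+o(1)$ by \eqref{eq:poly}. By \eqref{eq:center} this value stays away from $r$.

We may assume that the number of linear pieces of $H(0,\cdot)$ and their slopes are independent of $k$, and that their lengths converge in $[0,\infty]$. Some piece then has non-zero slope and positive limiting length. Let $s_k$ be the left endpoint of the first such piece, so that $H(0,s_k)\to r$.

Replace $\zeta$ by $e^{-s_k\lambda}\zeta$ in $u$ and in all the polynomials. The estimate \eqref{eq:poly} still holds on $|\zeta|\leq\frac12$, and now
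\begin{equation}\label{eq:first}
H(0,s)\to r+sv_0\quad\text{for all small }s\geq0,\qquad\text{with }v_0\neq0.
\end{equation}
Multiplying every $P_b$ by a constant $c$ and every $P_{i,\alpha}$ by $c^a$ changes neither \eqref{eq:poly} nor $H$. So we may assume that $\max_b\|P_b\|_{0,0}=1$, and that the limit
$$
\kappa_Q=\lim\lambda^{-1}\log\|Q\|_{0,0}\in[-\infty,0]
$$
exists for each of our polynomials $Q$. By \eqref{eq:first}, $\max_\alpha\kappa_{P_{i,\alpha}}=-r_i$ is finite.

\subsection{The limit tree}

We may assume that the degrees of the polynomials are independent of $k$. Label their roots, with multiplicity, and add the point $0$ to the list. We may also assume that
$$
\delta(p,q)=\lim\big(-\lambda^{-1}\log|p-q|\big)\in[-\infty,\infty]
$$
exists for any two labels. It satisfies $\delta(p,q'')\geq\min(\delta(p,q'),\delta(q',q''))$.

Let $R$ be the set of labels $p$ with $\delta(p,0)>0$. It contains $0$. Define
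$$
\Gamma=\big(R\times[0,\infty)\big)\big/\sim,\qquad (p,s)\sim(q,s)\iff s\leq\delta(p,q).
$$
This is a metric tree with root $(0,0)$ and finitely many ends, all of them unbounded. It does not branch at the root, because $\delta>0$ on $R$.

For $p\in R$ and $s\geq0$ we have
\begin{equation}\label{eq:limit}
\lambda^{-1}\log\|Q\|_{p,s}\to\kappa_Q-\sum_{q}\min(s,\delta(p,q)),
\end{equation}
where $q$ runs over the roots of $Q$ which belong to $R$. Indeed, a root $q\notin R$ satisfies $|q|\geq e^{-o(\lambda)}$, so it contributes the same factor to $\|Q\|_{p,s}$ and to $\|Q\|_{0,0}$ up to $e^{o(\lambda)}$.

Hence $H$ converges to a continuous piecewise linear map $h\colon\Gamma\to\R^I$, with slopes in $\cM_d$. We take as vertices the root, the branch points of $\Gamma$, and the break points of $h$. The size of $R$, and the number of break points along each ray, are bounded in terms of $d$. This gives the bound $N(d)$. Part (2) of Proposition \ref{prop:tree} is \eqref{eq:first}.

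Next we relate $h$ to the maps $u_k$. Let $\xi=(p_1,s_0)$ be a point of $\Gamma$ other than the root, regarded as a vertex. Choose $p_1,\dots,p_l\in R$ representing the edges below $\xi$. Let $\eta>0$ be smaller than the length of every edge at $\xi$. Consider the connected planar domain
$$
V_k=\big\{|\zeta-p_1|\leq e^{-(s_0-\eta)\lambda}\big\}\setminus\bigcup_{j=1}^l\big\{|\zeta-p_j|<e^{-(s_0+\eta)\lambda}\big\}.
$$

\begin{lemma}\label{lem:region}
Every sequence $\zeta_k\in V_k$ has a subsequence along which $\lambda^{-1}\ell(u(\zeta_k))$ converges to $h(\xi')$, for some $\xi'\in\Gamma$ within distance $\eta$ of $\xi$. If $|\zeta_k-p_j|=e^{-s\lambda}$ with $0<|s-s_0|\leq\eta$, then we may take $\xi'=(p_j,s)$.
\end{lemma}

\begin{proof}
We may assume that one fixed $p_j$ is nearest to $\zeta_k$ among $p_1,\dots,p_l$, and that
$$
-\lambda^{-1}\log|\zeta_k-p_j|\to s\in[s_0-\eta,s_0+\eta].
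$$
We claim that $-\lambda^{-1}\log|\zeta_k-q|\to\min(s,\delta(p_j,q))$ for every $q\in R$.

If $\delta(p_j,q)>s_0+\eta$ or $\delta(p_j,q)<s_0-\eta$, this is the triangle inequality. Otherwise $\delta(p_j,q)=s_0$, and $\delta(p_{j'},q)>s_0+\eta$ for some $j'\neq j$. Then $|\zeta_k-q|$ is comparable to $|\zeta_k-p_{j'}|$. Since $p_j$ is nearest, this is in turn comparable to $\max(|\zeta_k-p_j|,|p_j-p_{j'}|)$. The claim follows.

Thus $\lambda^{-1}\log|Q(\zeta_k)|$ converges to the right-hand side of \eqref{eq:limit} at $(p_j,s)$. Now apply \eqref{eq:poly}.
\end{proof}

The functions $\ell_i$ are bounded below. Together with Definition \ref{def:adm} (3), the lemma shows that $h$ is non-negative and bounded. Its slope on an unbounded edge is therefore zero. This proves part (1) of Proposition \ref{prop:tree}.

\subsection{Balancing}

We prove part (3). Let $\xi$ and $J$ be as there. Choose $c>0$ with $h_i(\xi)>2c$ for all $i\in J$. For small $\eta$ and large $k$, Lemma \ref{lem:region} gives
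\begin{equation}\label{eq:near}
\ell_i\circ u\geq c\lambda\quad(i\in J),\qquad
\ell_i\circ u\leq 2aM\eta\lambda\quad(i\notin J)\qquad\text{on }V_k.
\end{equation}
So $u(V_k)$ lies in smaller and smaller neighborhoods of $D_J$. In particular $D_J\neq\emptyset$, and hence $|J|\leq m$. If $J\neq\emptyset$, then since $V_k$ is connected we may assume that $u(V_k)$ approaches a single stratum in $D_J$.

We use one elementary fact. Let $f$ be a nowhere vanishing holomorphic function on an annulus centered at $p$. Then the mean of $-\lambda^{-1}\log|f|$ over the circle $|\zeta-p|=e^{-s\lambda}$ is an affine function of $s$, whose slope is the winding number of $f$.

\subsubsection*{The case $|J|=m$}

The stratum is a point. For $i\in J$ let $z'_i$ be a local equation of $D_i$ at this point. The function $z_i'\circ u$ is holomorphic and nowhere zero on $V_k$, and
$$
-\log|z_i'\circ u|=\ell_i\circ u+O(1).
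$$
By Lemma \ref{lem:region} and the fact above, for large $k$ its winding number is the $i$-th entry of $v$ on the outer boundary circle of $V_k$. It is the $i$-th entry of $v_j$ on the $j$-th inner circle. The argument principle gives the $i$-th entry of the equation $v=\sum v_j$.

For $i\notin J$, the function $\ell_i$ is bounded near the point, so the $i$-th entries of all the slopes vanish. This proves (a).

\subsubsection*{The case $|J|=m-1$}

The stratum is a curve $C$. Suppose that $v\notin\R^J$. Since $h\geq0$, some $h_i$ with $i\notin J$ is positive just above $\xi$. Hence $C$ meets $D_i$. By Lemma \ref{lem:strata}, $C\cong\bP^1$ contains exactly two zero-dimensional strata $x'$ and $x''$. These are the only points where $C$ meets components outside $J$.

Take a twist of $\cO(1)$ so large that all of its sections on $C$ extend to $\cX$, and let $g$ be its degree on $C$. Extend two sections which vanish to order $g$ at $x'$ and at $x''$ respectively, and let $w$ be their ratio. Then $w$ is a holomorphic map from a neighborhood of $C$ to $\bP^1$. On $C$, its only zero is $x'$ and its only pole is $x''$. The function $w$ is chosen before $\eta$.

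Near $x'$ take coordinates $z'_i$ $(i\in J)$ and $z'$ which define the components of $D$ there. Then
$$
w=(z')^g\cdot(\text{unit})+O\big(\max_{i\in J}|z_i'|\big).
$$
Choose $\eta$ so small that $2gaM\eta<c$. By \eqref{eq:near}, the first term then dominates on $u(V_k)$. The same applies to $1/w$ near $x''$. Near the rest of $C$, both $\log|w|$ and the $\ell_i$ with $i\notin J$ are bounded. We conclude that $w\circ u$ is holomorphic and nowhere zero on $V_k$, and that
\begin{equation}\label{eq:w}
\big|\log|w\circ u|\big|=g\sum_{i\notin J}\ell_i\circ u+O(1)\quad\text{on }V_k.
\end{equation}

Suppose that all $v_j$ lie in $\R^J$. Then $\sum_{i\notin J}h_i$ vanishes on the edges below $\xi$. By \eqref{eq:w} and Lemma \ref{lem:region}, $w\circ u$ has winding number zero on every inner boundary circle for large $k$.

On the edge above $\xi$, we have $\sum_{i\notin J}h_i=\gamma(s_0-s)$ with $\gamma>0$. So $\log|w\circ u|$ has constant sign on the annulus where $s_0-\eta\leq s\leq s_0-\eta/2$. The winding number of $w\circ u$ there is $\pm g\gamma\neq0$. This contradicts the argument principle, and proves (b). The proof of Proposition \ref{prop:tree} is complete.\qed

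\section{Walls}\label{sec:walls}

We define finite sets $\cV_j$ of rational linear subspaces of $\R^I$, all of dimension at most $m-1$. Let $\cV_0$ consist of the coordinate subspaces of dimension at most $m-1$. Let $\cV_{j+1}$ consist of $\cV_j$ together with all subspaces
$$
(V\cap V')+\R v,\qquad V,V'\in\cV_j,\quad\dim(V\cap V')\leq m-2,\quad v\in\cM_d.
$$
Here $V=V'$ is allowed.

For each $V\in\cV_{N(d)}$, choose a rational linear hyperplane of $\R^m$ containing $V\cap\R^m$. Let $\cW_d$ be the union of these hyperplanes.

\begin{lemma}\label{lem:walls}
If there is an admissible sequence of degree at most $d$ at $r$, then $r\in\cW_d$.
\end{lemma}

\begin{proof}
Let $(\Gamma,h)$ be given by Proposition \ref{prop:tree}. The \emph{height} of an edge is the largest number of edges in a descending path which starts with it. We claim that $h$ maps each edge of height at most $j$ with non-zero slope into a member of $\cV_j$. Applied to the edge at the root, this proves the lemma.

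An edge of height one is unbounded and has slope zero, so the claim holds for $j=1$. Consider an edge of height $j+1$ with slope $v\neq0$. Let $\xi$ be its lower vertex, and use the notation of Proposition \ref{prop:tree} (3). The image of the edge lies in the span of $h(\xi)$ and $v$. It therefore suffices to do one of the following:
\begin{itemize}
\item find $V,V'\in\cV_j$ with $h(\xi)\in V\cap V'$ and $\dim(V\cap V')\leq m-2$, or
\item find $V\in\cV_j$ containing both $h(\xi)$ and $v$.
\end{itemize}

If $|J|\leq m-2$, take $V=V'=\R^J$.

Suppose that $|J|=m-1$. If $v\in\R^J$, take $V=\R^J$. Otherwise some edge below $\xi$ has slope outside $\R^J$. By induction it maps into some $V\in\cV_j$, and $V$ contains both $h(\xi)$ and that slope. So $V\cap\R^J$ is a proper subspace of $V$, and has dimension at most $m-2$. Take $V'=\R^J$.

Suppose that $|J|=m$. Since $v=\sum v_i\neq0$, some edges below $\xi$ have non-zero slope. By induction each of them maps into a member of $\cV_j$, which contains $h(\xi)$ and its slope. If two of these subspaces, possibly equal, intersect in dimension at most $m-2$, we are done. Otherwise they all coincide with one subspace $V$ of dimension $m-1$. Then $V$ contains every $v_i$, and hence contains $v$.
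\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply the above to the pair in Lemma \ref{lem:model}. Suppose that the statement about disks fails. Then there are $t_k\to0$, points $r_k\to r\in K$, and non-constant disks $u_k$ in $X_{t_k}$ of degree at most $d$ with boundary on $\bT_{r_k,t_k}$. Put $\lambda_k=-\log|t_k|$.

Conditions (1) and (2) of Definition \ref{def:adm} are clear. The function $t$ lies in the ideal of each $D_i$, so $\ell_i\leq-\log|t|+O(1)$. This gives (3). If $u_k$ were contained in $\bB$, then each $\log|z_i\circ u_k|$ would be harmonic with constant boundary value, and $u_k$ would be constant. This gives (4). By Lemma \ref{lem:walls} we have $r\in\cW_d$, a contradiction.

Now suppose that there are non-constant spheres of degree at most $d$ meeting $\bT_{r_k,t_k}$. A non-constant sphere cannot lie in $\bB$. Delete from each domain a sufficiently small disk around a point mapping to the torus. The remaining disks form an admissible sequence, and we reach the same contradiction.
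\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The argument is the same, with $m=n$. Only condition (3) of Definition \ref{def:adm} needs a new proof.

Let $f_1,\dots,f_p$ generate the coordinate ring of $U$. They have poles of finite order along $D$, so $\log|f_j|\leq C\lambda$ on the boundary tori. By the maximum principle the same bound holds on the disks. For each $i$ the sections $F_{i,\alpha}$ have no common zero on $U$. The Nullstellensatz then gives
$$
\ell_i\leq C'\big(1+\log^+\max_j|f_j|\big)\quad\text{on }U,
$$
and (3) follows.
\end{proof}

\begin{remark}
Lemma \ref{lem:walls} uses the boundary tori only through Definition \ref{def:adm} (1). It therefore applies to any family of boundary conditions whose logarithmic position converges to $r$, whether or not they are exact torus orbits.
\end{remark}

\section{Lagrangian tori without small disks}\label{sec:symp}

In this section we prove Theorem \ref{thm:B}. The tori $\bT_{r,t}$ move as $t\to0$. We show that, after a change of K\"ahler potential, each of them represents one and the same Lagrangian torus in $(X,\omega)$.

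We write $\widetilde{\max}$ for a regularized maximum \cite[I.5.18]{Dem}. It agrees with the maximum when its two arguments differ by at least $\frac1{20}$. It preserves convexity and plurisubharmonicity, in both the weak and the strict sense.

\subsection{The vanishing tori}

By Lemma \ref{lem:model} (3), we may regard $x$ and the coordinates $z_i$ as living on $\cY$.

We first make $\omega$ standard near $x$. Choose a local potential of $\omega$ which is at least $2c\sum|z_i|^2$ near $x$, for some $c>0$, and which vanishes at $x$. Replace it by a sufficiently sharp regularized maximum with $c\sum|z_i|^2+c'$, where $c'>0$ is small. This does not change the class of $\omega$. So by Moser's theorem it does not change $(X,\omega)$. After shrinking the ball and rescaling $z$, $t$ and $\omega$, we may assume that
$$
\omega=dd^c\varphi\quad\text{on }\bB,\qquad\varphi=\sum|z_i|^2.
$$

Let $t>0$. The torus $T^n\subset U(1)^{n+1}$ which preserves $z_1\cdots z_{n+1}$ acts freely on $X_t\cap\bB$. Invariant functions are functions of $y=(\log|z_i|)$ on the affine hyperplane $\sum y_i=\log t$. An invariant function $f$ is a K\"ahler potential exactly when its Hessian in $y$ is positive definite. Up to a constant factor, the moment map of $dd^cf$ is the gradient
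$$
\nabla f\in\R^{n+1}/\R(1,\dots,1)\cong\R^n.
$$

For $\mu$ in a small ball $P$ around $0$, and for small $t$, the level set
$$
L_{\mu,t}=\{\nabla\varphi=\mu\}\subset X_t\cap\bB
$$
is a single orbit, contained in $\{\varphi<\frac15\}$. Symplectic parallel transport in $t$ preserves the moment map, so it identifies the pairs $(X_t,L_{\mu,t})$ for different $t$. We denote this pair by $(X,L_\mu)$. Action-angle coordinates give the embedding $T^n\times P\to X$.

Since $K_\cX+X_0\sim0$, the holomorphic volume form of $X_t$ has the form
$$
g\cdot d\log z_1\wedge\dots\wedge d\log z_n\quad\text{on }X_t\cap\bB,
$$
where $g$ is holomorphic and nowhere zero on $\bB$. As $g$ has a logarithm on $\bB$, the Maslov class of $L_\mu$ vanishes. The integral of the volume form over $L_{\mu,t}$ tends to $\pm(2\pi i)^ng(x)\neq0$ as $\mu,t\to0$. This proves Theorem \ref{thm:B} (1).

\subsection{Moving the torus by changing the potential}

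We use the following form of Moser's theorem. Let $\omega_s=\omega_0+s\,dd^c\chi$, $s\in[0,1]$, be K\"ahler forms on $X_t$. Suppose that on $X_t\cap\bB$ the function $\chi$ is invariant, and that $\omega_s$ has invariant potential $f_s=f_0+s\chi$. The Moser vector field is $\omega_s$-dual to $-d^c\chi$. Its flow intertwines the moment maps $\nabla f_s$ on $\bB$, as one sees by differentiating in $s$. So if the level sets $\{\nabla f_s=\mu\}$ are orbits which stay in a compact subset of $\bB$, then the flow carries them to one another.

Fix $\mu\in P$, and let $\epsilon\in\R^{n+1}$ be its representative with $\sum\epsilon_i=0$. Let $s_i$ be the section which defines the $i$-th component of the special fiber of $\cY$ through $x$. Choose Hermitian metrics with $\|s_i\|=|z_i|$ on $\bB$, and put
$$
\chi=\sum\epsilon_i\log\|s_i\|.
$$
Away from the special fiber, $dd^c\chi$ agrees with a smooth form on $\cY$ of size $O(|\epsilon|)$, which vanishes on $\bB$. Shrinking $P$, we may assume that $\omega^\epsilon=\omega+dd^c\chi$ is K\"ahler on $\cY$.

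Now fix $r\in\sigma$, and let $t>0$ be so small that $\varphi<\frac15$ on $\bT_{r,t}$. This torus is the orbit at $y_r=r\log t$. Choose $\eta>0$ such that $\eta|y-y_r|^2\leq\frac1{20}$ on $X_t\cap\bB$, and define
$$
\widetilde\varphi=\widetilde{\max}\big(\varphi,\ \tfrac14+\eta|y-y_r|^2\big),\qquad
\omega'=\omega^\epsilon+dd^c(\widetilde\varphi-\varphi).
$$
The function $\widetilde\varphi-\varphi$ vanishes where $\varphi\geq\frac12$, and we extend it by zero to $X_t$. The function $\widetilde\varphi$ is strictly convex in $y$, with its critical point at $y_r$. In particular $\omega'$ is a K\"ahler form on $X_t$.

\begin{lemma}\label{lem:moser}
There is a symplectomorphism $(X_t,\omega)\to(X_t,\omega')$ which takes $L_{\mu,t}$ to $\bT_{r,t}$.
\end{lemma}

\begin{proof}
First pass from $\omega$ to $\omega^\epsilon$, through the local potentials $\varphi+s\sum\epsilon_iy_i$. The level set at $\mu$ is $\{\nabla\varphi=(1-s)\mu\}$, which stays in $\{\varphi<\frac15\}$.

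Next pass from $\omega^\epsilon$ to $\omega'$, through the local potentials
$$
(1-s)\varphi+s\widetilde\varphi+\sum\epsilon_iy_i.
$$
The level set at $\mu$ is the orbit at the minimum of the strictly convex function $(1-s)\varphi+s\widetilde\varphi$. It stays in $\{\varphi\leq\frac12\}$, because outside that set the function equals $\varphi$. For $s=1$ it is $\bT_{r,t}$.
\end{proof}

\subsection{Area controls degree}

\begin{lemma}\label{lem:area}
There is a constant $C$, independent of $r$ and $t$, such that
$$
\deg u\leq C\int u^*\omega'
$$
for every holomorphic sphere $u$ in $X_t$, and for every holomorphic disk $u$ with boundary on $\bT_{r,t}$.
\end{lemma}

\begin{proof}
Put $\varphi^\flat=\widetilde{\max}(\varphi,\frac14)$ and $\omega^\flat=\omega^\epsilon+dd^c(\varphi^\flat-\varphi)$. This is a semipositive form on $\cY$, independent of $r$ and $t$, and it is K\"ahler outside $\bB$. On $X_t$ we have
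$$
\omega'-\omega^\flat=dd^c(\widetilde\varphi-\varphi^\flat).
$$
The differential of $\widetilde\varphi-\varphi^\flat$ vanishes at every point of $\bT_{r,t}$. By Stokes' theorem, $\int u^*\omega'=\int u^*\omega^\flat$.

Let $\mathcal H\subset\cY$ be the closure of the part of $\{Z_0=0\}$ lying over $S\setminus\{0\}$. It is disjoint from $\overline\bB$. Choose a Hermitian metric on $\cO(\mathcal H)$ for which the defining section has norm one on $\bB$, and let $\theta$ be its Chern form. The Poincar\'e-Lelong formula gives $\deg u=\int u^*\theta$. The form $\theta$ vanishes on $\bB$, and $\omega^\flat$ is K\"ahler on the compact complement of $\bB$. Hence $\theta\leq C\omega^\flat$ for some $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} (2)]
Given $\mu$ and $E$, take an integer $d\geq CE$ and a point $r\in\sigma\setminus\cW_d$. Take $t>0$ so small that Theorem \ref{thm:A} applies to $K=\{r\}$.

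By Lemma \ref{lem:area}, the torus $\bT_{r,t}$ bounds no non-constant disk of $\omega'$-area at most $E$, and it meets no non-constant sphere of $\omega'$-area at most $E$. A non-constant stable disk contains either a non-constant disk component or a non-constant sphere component which meets the torus. So there is no non-constant stable disk of area at most $E$.

Finally, pull back the complex structure of $X_t$ by parallel transport and by the symplectomorphism of Lemma \ref{lem:moser}.
\end{proof}

\section{Application to Floer theory}\label{sec:floer}

We recall what we need from \cite{FOOO,Fuk10}. Let $L$ be a spin Lagrangian submanifold with zero Maslov class, and let $\nabla$ be a local system on $L$ with holonomy in $\Lambda_{\rm U}$. A compatible almost complex structure, together with auxiliary choices, gives a graded filtered $A_\infty$-structure
$$
m_k=\sum_\beta T^{\omega(\beta)}\,\mathrm{hol}_\nabla(\partial\beta)\,m_{k,\beta}
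$$
on $H^*(L;\Lambda_0)$, called a canonical model. The operations $m_{k,\beta}$ with $0<\omega(\beta)\leq E$ vanish if there is no non-constant stable disk of area at most $E$. Any two canonical models are related by a filtered $A_\infty$-isomorphism.

For $b\in H^1(L;\Lambda_+)$, put $m(e^b)=\sum_km_k(b,\dots,b)$. The brane $(L,\nabla,b)$ is unobstructed if $m(e^b)=0$. In that case its Floer cohomology is the cohomology of the deformed differential $m_1^b$.

We also use the invariant $\Psi(L)\in(0,\infty]$ of Shelukhin-Tonkonog-Vianna \cite{STV}. It is the least area of a class $\beta$ for which the symmetrization of some $m_{k,\beta}$ is non-zero on odd cohomology. They prove that $\Psi$ is independent of choices and invariant under Hamiltonian isotopy. They also prove that it is continuous and concave along any Lagrangian isotopy whose flux is linear in time \cite[Theorem A]{STV}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
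(1) Fix $E$, and use the complex structure given by Theorem \ref{thm:B}. Represent cohomology classes of the torus by translation invariant forms, which are closed under the wedge product. The resulting canonical model is congruent to the exterior algebra modulo $T^E$. Hence
\begin{equation}\label{eq:cong}
m(e^b)\equiv0\quad\text{and}\quad m_1^b\equiv0\pmod{T^E}\qquad\text{for all }b\in H^1(L_\mu;\Lambda_+).
\end{equation}

An isomorphism $f$ to another canonical model $m'$ induces a bijection $b\mapsto f_*b$ of $H^1(L_\mu;\Lambda_+)$. It also induces invertible $\Lambda_0$-linear maps $f_1^b$ such that
$$
m'(e^{f_*b})=f_1^b\big(m(e^b)\big).
$$
Moreover $f_1^b$ intertwines $m_1^b$ with the differential of $m'$ deformed by $f_*b$, up to terms linear in $m(e^b)$. So \eqref{eq:cong} holds in every canonical model.

Now fix one model and let $E\to\infty$. We obtain $m(e^b)=0$ and $m_1^b=0$, which proves (1).

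(2) Theorem \ref{thm:B} gives $\Psi(L_\mu)\geq E$ for all $E$, so $\Psi(L_\mu)=\infty$. Let $L^s$, $s\in[0,1]$, be a Lagrangian isotopy which starts at $L_\mu$.

For $s'$ close to $s$, the torus $L^{s'}$ is the graph of a small closed $1$-form $\alpha$ in a Weinstein neighborhood of $L^s$. The graphs of $\tau\alpha$, for $\tau\in[-1,2]$, form an isotopy with linear flux. A positive concave function on an interval which is infinite at one point is infinite on the whole interior. Hence $\Psi(L^s)=\infty$ if and only if $\Psi(L^{s'})=\infty$. It follows that $\Psi(L^s)=\infty$ for all $s$.

Thus for each class $\beta$, the symmetrized operations $m_{k,\beta}$ of $L^s$ vanish on $H^1$. This gives $m(e^b)=0$ for every $\nabla$ and every $b$.
\end{proof}

\end{document}
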